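\documentclass[a4paper,10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{\bf Correlation inequalities for vector ferromagnets\\ with any number of components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This work proves correlation inequalities for the classical $O(N)$ ferromagnet that hold for every $N\geq2$, on every finite graph and at every temperature. The main result is a second Griffiths inequality for monomials of any degree in the null coordinates of the spins. It implies the three-point Griffiths inequality $\av{s_a\cdot s_c}\geq\av{s_a\cdot s_b}\av{s_b\cdot s_c}$, which the classical methods give for $N\leq4$. The Lebowitz inequality is proven whenever two of its four sites coincide, and the Gaussian inequality of order $2n$ is proven up to the factor $(n^n/n!)^2$. The unrestricted Griffiths and Lebowitz inequalities are not settled here.
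\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

Since the 1960s, much of the rigorous theory of ferromagnets has rested on a few correlation inequalities. For the Ising model, these include the two inequalities of Griffiths~\cite{griffiths}, the GHS inequality~\cite{ghs}, the Lebowitz inequality~\cite{lebowitz} and Newman's Gaussian inequality~\cite{newmangauss}. Extending them to spins in the unit sphere of $\rr^N$ has proven difficult. Ginibre obtained the second Griffiths inequality for $N=2$ in~\cite{ginibre}. For $N=3,4$, inequalities between Cartesian components are due to Dunlop~\cite{dunlop76} and to Kunz, Pfister and Vuillermot~\cite{kpv}, and the Gaussian inequality to Bricmont~\cite{bricmont}. Their arguments split a spin into two parts of dimension at most two, and therefore stop at $N=4$. For general $N$, Sylvester found an obstruction to Ginibre's approach~\cite{sylvester}, and Herbst treated non-interacting spins~\cite{herbst}. The second Griffiths inequality for arbitrary products of scalar products is one of Simon's problems~\cite{simon}, already for $N=3$.

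Our aim is to remove the restriction $N\leq4$ from several of these statements. Let $s_a^0,\ldots,s_a^{N-1}$ be the components of the spin at the site $a$ and set $z_a:=s_a^1-is_a^0$. For every $N\geq2$, in any nonnegative field along the axis of $s^1$, we prove that
\[\av{z^A\,\overline z^B}_h\ \geq\ \av{z^A}_h\,\av{\overline z^B}_h\ \geq\ \av{z^{A+B}}_h\]
for all multi-indices $A,B$. We deduce that, in zero field,
\begin{equation}\label{eq:threepoint}
\av{s_a\cdot s_c}\geq\av{s_a\cdot s_b}\,\av{s_b\cdot s_c}
\end{equation}
for any three sites. This is the form of the second Griffiths inequality on which the existence of the correlation length is usually based. We also prove the Lebowitz inequality when two sites coincide, a general bound on the fourth Ursell function, and the Gaussian inequality up to a factor that depends only on its order. We know of no earlier proof of these results for $N\geq5$.

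This falls short of a full extension of the scalar theory. We do not prove the second Griffiths inequality in Simon's form, the GHS inequality, or the Lebowitz inequality for four distinct sites. Remark~\ref{rmk:limit} shows a limit of our method.

Deriving inequalities from the location of the zeros of the partition function is an idea of Newman~\cite{newmanly}. We combine it with the Rayleigh inequality for stable polynomials, as used in~\cite{branden,bbl}, on a tube over a product of Lorentz cones.

Section~\ref{sec:prelim} sets up the model in Subsection~\ref{subsec:model} and stable functions in Subsection~\ref{subsec:stable}. Subsection~\ref{subsec:tube} states the property of the partition function on which all later results rely.

Section~\ref{sec:griffiths} treats inequalities of Griffiths type. The main theorem is in Subsection~\ref{subsec:null} and inequality~\eqref{eq:threepoint} is in Subsection~\ref{subsec:threepoint}.

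Section~\ref{sec:gaussian} treats upper bounds: those of order four in Subsection~\ref{subsec:lebowitz}, those of arbitrary order in Subsection~\ref{subsec:gauss}.

The Appendix proves the property stated in Subsection~\ref{subsec:tube}.

\section{Vector ferromagnets and stable functions}\label{sec:prelim}

In this section we fix the notation and collect the tools that do not depend on the particular inequality under study.

\subsection{The $O(N)$ model}\label{subsec:model}

\begin{assumption}
We fix an integer $N\geq2$, a finite nonempty set $\Lambda$ of sites and a coupling $J_{ab}\geq0$ for each unordered pair $\{a,b\}$ of distinct sites.
\end{assumption}

The standard basis of $\rr^N$ is $(e_0,\ldots,e_{N-1})$. A dot denotes the Euclidean scalar product and its complex bilinear extension.

\begin{definition}
Let $ds$ be the uniform probability measure on $(S^{N-1})^\Lambda$. The \emph{partition function} in the field $h\in(\cc^N)^\Lambda$ is
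\[Z(h):=\int\exp\Big(\sum_{\{a,b\}}J_{ab}\,s_a\cdot s_b+\sum_ah_a\cdot s_a\Big)\,ds\,.\]
For real $h$, we write $\av{\cdot}_h$ for the corresponding expectation and $\av{f;g}_h:=\av{fg}_h-\av f_h\av g_h$. The subscript is omitted when $h=0$. The field is \emph{aligned} if $h_a=k_ae_1$ with $k_a\geq0$ for all $a$.
\end{definition}

\begin{definition}
The \emph{null coordinates} of $s_a$ are $z_a:=s_a^1-is_a^0$ and $\overline z_a:=s_a^1+is_a^0$. For $A\in\nn^\Lambda$, we set $z^A:=\prod_az_a^{A_a}$ and $\overline z^A:=\prod_a\overline z_a^{A_a}$.
\end{definition}

The first Griffiths inequality is classical for all $N$. We recall it in the form we need.

\begin{lemma}\label{lem:first}
In an aligned field, every monomial in the $s_a^j$ has nonnegative expectation, and $\av{z^A\overline z^B}_h\geq0$ for all $A,B\in\nn^\Lambda$. The last inequality is strict if $k_a>0$ for all $a$.
\end{lemma}

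\begin{proof}
The exponent in $Z(h)$ is a polynomial with nonnegative coefficients in the $s_a^j$, and every monomial in these variables has nonnegative integral. Expanding the exponential gives the first statement. Since
\[s_a\cdot s_b=\tfrac12(z_a\overline z_b+\overline z_az_b)+\sum_{j\geq2}s_a^js_b^j\,,\qquad s_a^1=\tfrac12(z_a+\overline z_a)\,,\]
the exponent also has nonnegative coefficients in $z_a,\overline z_a,s_a^2,\ldots,s_a^{N-1}$. The integral of $z^k\overline z^l\prod_{j\geq2}(s^j)^{m_j}$ over the sphere is positive if $k=l$ and all $m_j$ are even, and zero otherwise. This gives the second statement. If all $k_a$ are positive, the expansion contains $\overline z^Az^B$ with a positive coefficient.
\end{proof}

\begin{remark}\label{rmk:isotropy}
In zero field, set
\[g_{ab}:=\av{s_a^0s_b^0}=\tfrac1N\av{s_a\cdot s_b},\qquad S(ab|cd):=\av{s_a^0s_b^0s_c^1s_d^1},\qquad U(ab|cd):=S(ab|cd)-g_{ab}g_{cd}\,.\]
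Invariance under $O(N)$ implies
\begin{equation}\label{eq:isotropy}
\av{s_a^js_b^ks_c^ls_d^m}=\delta_{jk}\delta_{lm}\,S(ab|cd)+\delta_{jl}\delta_{km}\,S(ac|bd)+\delta_{jm}\delta_{kl}\,S(ad|bc)\,.
\end{equation}
Hence the fourth Ursell function of a single component is
\[u_4(a,b,c,d):=\av{s_a^1s_b^1s_c^1s_d^1}-g_{ab}g_{cd}-g_{ac}g_{bd}-g_{ad}g_{bc}=U(ab|cd)+U(ac|bd)+U(ad|bc)\,.\]
\end{remark}

\subsection{Stable functions on a tube}\label{subsec:stable}

We use the Lorentz form $q(v):=(v^0)^2-\sum_{j\geq1}(v^j)^2$ and its cone $C:=\{v\in\rr^N:v^0>0,\ q(v)>0\}$. We set
\[V:=(\rr^N)^\Lambda,\qquad\Gamma:=C^\Lambda,\qquad T:=V+i\Gamma\,.\]
The derivative in the direction $v\in V$ is denoted by $\partial_v$.

\begin{definition}
An entire function on $V+iV$ is \emph{stable} if it has no zeros in $T$. The class $\LL$ consists of the locally uniform limits of stable polynomials.
\end{definition}

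By Hurwitz's theorem, every element of $\LL$ is stable or identically zero. Stability is preserved by positive dilations and by translations by elements of $V+i\overline\Gamma$.

\begin{example}\label{ex:quadric}
For $a\in\Lambda$ and $r>0$, the polynomial $p\mapsto1-q(p_a)/r$ is stable. Indeed, let $p_a=x+iy$ with $y\in C$. If $q(p_a)$ is real, then $x$ is Lorentz-orthogonal to $y$. Thus $q(x)\leq0$ and $q(p_a)=q(x)-q(y)<0$.
\end{example}

The next lemma contains the standard analogs of the Gauss--Lucas and Hermite--Biehler theorems.

\begin{lemma}\label{lem:standard}
Let $P$ be a stable polynomial.
\begin{enumerate}
\item If $v\in\Gamma$, then $\im(\partial_vP/P)\leq0$ in $T$, and $\partial_vP$ is stable or zero.
\item The real polynomial $P^\natural$ whose coefficients are the imaginary parts of those of $P$ is stable or zero.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p\in T$, the zeros $\tau_j$ of $\tau\mapsto P(p+\tau v)$ have negative imaginary parts. Hence $(\partial_vP/P)(p)=-\sum_j\tau_j^{-1}$ lies in the closed lower half-plane. If $\partial_vP/P$ vanishes at a point of $T$, it vanishes identically by the open mapping theorem.

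Now set $P^*(p):=\overline{P(\overline p)}$, so that $2iP^\natural=P-P^*$. For $x\in V$ and $y\in\Gamma$, the polynomial $\tau\mapsto P(x+\tau y)$ has no zeros in the upper half-plane. Comparing its linear factors at $\tau=\pm i$ gives $|P(x-iy)|\leq|P(x+iy)|$. Thus $|P^*/P|\leq1$ in $T$. If $P^\natural$ has a zero in $T$, the maximum principle gives $P^*/P\equiv1$.
\end{proof}

\begin{proposition}[Rayleigh inequality]\label{prop:rayleigh}
Let $f\in\LL$ and $u,v\in\overline\Gamma$. Then $\partial_vf\in\LL$. If $f$ is real-valued on $V$, then
\[\partial_uf\;\partial_vf-f\;\partial_u\partial_vf\geq0\qquad\text{on }V\,.\]
\end{proposition}

\begin{proof}
The class $\LL$ is closed and contains $0$, so by continuity we may take $u,v\in\Gamma$. The first statement then follows from Lemma~\ref{lem:standard}. For the second, we may assume $f\not\equiv0$. Passing to the limit in Lemma~\ref{lem:standard} gives $\im(\partial_vf/f)\leq0$ in $T$. If $p\in V$ and $f(p)\neq0$, then for small $\varepsilon>0$
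\[0\geq\im\frac{\partial_vf}{f}(p+i\varepsilon u)=\varepsilon\,\partial_u\Big(\frac{\partial_vf}{f}\Big)(p)+O(\varepsilon^2)\,.\]
This is the required inequality at $p$, and such points $p$ are dense in $V$.
\end{proof}

For polynomials that are stable on a product of half-planes, see~\cite{branden,bbl}.

\subsection{Stability of the partition function}\label{subsec:tube}

We regard $e_0$ as a time direction, by making that component of the field imaginary.

\begin{definition}
For $p\in V+iV$, we set $F(p):=Z(h)$, where $h_a^0:=-ip_a^0$ and $h_a^j:=p_a^j$ for $j\geq1$.
\end{definition}

The symmetry $s^0\mapsto-s^0$ shows that $F$ is real-valued on $V$. A real field $h$ with $h_a\perp e_0$ for all $a$ corresponds to the point $p=h$ of $V$.

\begin{proposition}\label{prop:tube}
The function $F$ belongs to $\LL$.
\end{proposition}

This is a property of Lee--Yang type~\cite{leeyang}. For $N=2,3$, results of this kind are in~\cite{dunlopnewman,dunlop79,liebsokal}. It serves as a tool here, and the Appendix gives a proof valid for every $N$. Its first consequence is that transverse correlations dominate all the others.

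\begin{corollary}\label{cor:domination}
Let $h$ be a real field with $h_a\perp e_0$ for all $a$. If $\xi,\eta\perp e_0$ are unit vectors, then
\[\av{\xi\cdot s_a\,;\,\eta\cdot s_b}_h\leq\av{s_a^0s_b^0}_h\qquad\text{for all }a,b\in\Lambda\,.\]
\end{corollary}

\begin{proof}
Let $u\in\overline\Gamma$ equal $e_0+\xi$ at $a$ and $0$ elsewhere. Let $v\in\overline\Gamma$ equal $e_0+\eta$ at $b$ and $0$ elsewhere. Propositions~\ref{prop:rayleigh} and~\ref{prop:tube} give
\[0\geq\partial_u\partial_v\log F(h)=\av{-is_a^0+\xi\cdot s_a\,;\,-is_b^0+\eta\cdot s_b}_h\,.\]
The terms that are odd in $s^0$ vanish, and the claim follows.
\end{proof}

\section{Inequalities of Griffiths type}\label{sec:griffiths}

We now apply the Rayleigh inequality to the derivatives of $F$ along two opposite light rays.

\subsection{Monomials in the null coordinates}\label{subsec:null}

We write $A+a$ for the multi-index obtained from $A$ by adding $1$ to $A_a$, and $|A|:=\sum_aA_a$.

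\begin{theorem}[Second Griffiths inequality for null monomials]\label{thm:null}
Let $h$ be aligned and set $W(A,B):=\av{z^A\overline z^B}_h$. For all $A,B\in\nn^\Lambda$ and $a,b\in\Lambda$,
\begin{align}
W(A+a,B+b)\,W(A,B)&\geq W(A+a,B)\,W(A,B+b)\,,\label{eq:super}\\
W(A+a+b,B)\,W(A,B)&\leq W(A+a,B)\,W(A+b,B)\,.\label{eq:sub}
\end{align}
Consequently,
\begin{equation}\label{eq:null}
\av{z^A\overline z^B}_h\ \geq\ \av{z^A}_h\av{\overline z^B}_h\ =\ \av{z^A}_h\av{z^B}_h\ \geq\ \av{z^{A+B}}_h\,.
\end{equation}
\end{theorem}

\begin{proof}
Let $u_a^\pm\in\overline\Gamma$ equal $e_0\pm e_1$ at $a$ and $0$ elsewhere. The derivative $\partial_{u_a^+}$ multiplies the integrand of $F$ by $z_a$, while $\partial_{u_a^-}$ multiplies it by $-\overline z_a$. The function
\[f:=\prod_c\partial_{u_c^+}^{A_c}\,\partial_{u_c^-}^{B_c}\,F\]
belongs to $\LL$ by Propositions~\ref{prop:rayleigh} and~\ref{prop:tube}. It is real-valued on $V$, and $f(h)=(-1)^{|B|}Z(h)\,W(A,B)$. The Rayleigh inequality for $f$ at the point $h$ is~\eqref{eq:super} when $(u,v)=(u_a^+,u_b^-)$, and it is~\eqref{eq:sub} when $(u,v)=(u_a^+,u_b^+)$.

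To prove~\eqref{eq:null}, we may assume by continuity that all $k_a$ are positive. Then $w:=\log W$ is well defined by Lemma~\ref{lem:first}, and $w(0,0)=0$. Choose chains $0=A^{(0)},\ldots,A^{(m)}=A$ and $0=B^{(0)},\ldots,B^{(n)}=B$ in which each step adds one site. By~\eqref{eq:super},
\[w(A^{(k)},B^{(l)})-w(A^{(k-1)},B^{(l)})-w(A^{(k)},B^{(l-1)})+w(A^{(k-1)},B^{(l-1)})\geq0\,.\]
Summing over $k,l$ gives $w(A,B)\geq w(A,0)+w(0,B)$. The same summation for $w(A^{(k)}+B^{(l)},0)$, with~\eqref{eq:sub}, gives $w(A+B,0)\leq w(A,0)+w(B,0)$. Finally, $W(0,B)=W(B,0)$ by the symmetry $s^0\mapsto-s^0$.
\end{proof}

\begin{corollary}\label{cor:field}
In an aligned field, $\av{s_a\cdot s_c}_h\geq\av{s_a}_h\cdot\av{s_c}_h$ for all $a,c\in\Lambda$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:first} and~\eqref{eq:null},
\[\av{s_a\cdot s_c}_h=\av{z_a\overline z_c}_h+\sum_{j\geq2}\av{s_a^js_c^j}_h\geq\av{z_a}_h\av{\overline z_c}_h=\av{s_a^1}_h\av{s_c^1}_h\,.\]
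The other components of $\av{s_a}_h$ vanish by symmetry.
\end{proof}

\subsection{The three-point inequality}\label{subsec:threepoint}

A field acting on a single site lets us return to the isotropic state.

\begin{theorem}[Three-point Griffiths inequality]\label{thm:threepoint}
For every $N\geq2$ and all $a,b,c\in\Lambda$,
\[\av{s_a\cdot s_c}\geq\av{s_a\cdot s_b}\,\av{s_b\cdot s_c}\,.\]
\end{theorem}

\begin{proof}
In zero field, $O(N)$-invariance shows that $s_b$ is uniformly distributed. It also shows that, given $s_b$, the conditional expectations of $s_a\cdot s_c$, $s_a$ and $s_c$ are
\[\av{s_a\cdot s_c},\qquad\av{s_a\cdot s_b}\,s_b,\qquad\av{s_b\cdot s_c}\,s_b\,.\]
Let $h$ equal $\rho e_1$ at $b$ and $0$ elsewhere, with $\rho>0$. This field changes the law of $s_b$, but not the conditional law of the other spins. Corollary~\ref{cor:field} therefore reads
\[\av{s_a\cdot s_c}\geq\av{s_a\cdot s_b}\,\av{s_b\cdot s_c}\,\av{s_b^1}_h^2\,.\]
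The law of $s_b$ has density proportional to $e^{\rho s_b^1}$, so $\av{s_b^1}_h\to1$ as $\rho\to\infty$.
\end{proof}

For $N=2$, Theorem~\ref{thm:threepoint} follows from~\cite{ginibre}. For $N=3,4$, it follows from~\cite{dunlop76,kpv}.

\begin{example}
If $b$ separates $a$ from $c$ in the graph of nonzero couplings, then $s_a$ and $s_c$ are conditionally independent given $s_b$. Equality then holds in Theorem~\ref{thm:threepoint}, for every $N$ and all values of the couplings.
\end{example}

The next consequence requires neither reflection positivity nor a finite range of interaction.

\begin{corollary}[Correlation length]
Let $G:\zz^d\to(0,1]$ be such that $G(x-y)$ is the pointwise limit of $\av{s_x\cdot s_y}$ along a sequence of finite $O(N)$ ferromagnets in zero field. Then
\[\nu(x):=-\lim_{n\to\infty}\frac1n\log G(nx)\]
exists for all $x\in\zz^d$. Moreover, $\nu(x+y)\leq\nu(x)+\nu(y)$ and $G(x)\leq e^{-\nu(x)}$.
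\end{corollary}

\begin{proof}
The function $-\log G$ is subadditive by Theorem~\ref{thm:threepoint}, so Fekete's lemma applies.
\end{proof}

\section{Inequalities of Lebowitz and Gaussian type}\label{sec:gaussian}

This section bounds higher correlations in terms of the two-point function $g$ of Remark~\ref{rmk:isotropy}.

\subsection{The fourth Ursell function}\label{subsec:lebowitz}

We begin with a version of the Lebowitz inequality in the sense of quadratic forms.

\begin{lemma}\label{lem:form}
For fixed $a,b\in\Lambda$, the symmetric matrix $\big(U(ac|bd)+U(ad|bc)\big)_{c,d\in\Lambda}$ is negative semidefinite.
\end{lemma}

\begin{proof}
Take $k\in\rr^\Lambda$, with entries of any sign, and let $h_c=\varepsilon k_ce_1$. Then
\begin{align*}
\av{s_a^1;s_b^1}_h&=g_{ab}+\frac{\varepsilon^2}2\sum_{c,d}k_ck_d\,u_4(a,b,c,d)+O(\varepsilon^4)\,,\\
\av{s_a^0s_b^0}_h&=g_{ab}+\frac{\varepsilon^2}2\sum_{c,d}k_ck_d\,U(ab|cd)+O(\varepsilon^4)\,.
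\end{align*}
By Corollary~\ref{cor:domination}, the first quantity does not exceed the second. We compare the terms of order $\varepsilon^2$ and use Remark~\ref{rmk:isotropy}.
\end{proof}

\begin{theorem}\label{thm:lebowitz}
For every $N\geq2$ and all $a,b,c,d\in\Lambda$, the following hold.
\begin{enumerate}
\item $u_4(a,b,c,c)\leq0$.
\item With $\alpha:=g_{ab}g_{cd}$, $\beta:=g_{ac}g_{bd}$ and $\gamma:=g_{ad}g_{bc}$,
\[|u_4(a,b,c,d)|\leq\sqrt{\alpha\beta}+\sqrt{\alpha\gamma}+\sqrt{\beta\gamma}\,.\]
In particular, $\av{s_a^1s_b^1s_c^1s_d^1}\leq2(\alpha+\beta+\gamma)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The diagonal entries in Lemma~\ref{lem:form}, together with Lemma~\ref{lem:first}, give
\begin{equation}\label{eq:diagonal}
-g_{ac}g_{bc}\leq U(ac|bc)\leq0\,.
\end{equation}
Since $s_c\cdot s_c=1$, formula~\eqref{eq:isotropy} gives $N\,S(ab|cc)+2S(ac|bc)=g_{ab}$. As $g_{cc}=1/N$, we obtain $U(ab|cc)=-\frac2NS(ac|bc)\leq0$. Hence $u_4(a,b,c,c)=U(ab|cc)+2U(ac|bc)\leq0$.

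By Lemma~\ref{lem:form}, the Cauchy--Schwarz inequality and~\eqref{eq:diagonal},
\[|U(ac|bd)+U(ad|bc)|\leq2\sqrt{U(ac|bc)\,U(ad|bd)}\leq2\sqrt{\beta\gamma}\,.\]
Permuting the sites gives the analogous bounds for the other two sums of two terms of $u_4$. The three sums add up to $2u_4$, which proves the bound on $|u_4|$. The last statement follows from the inequality of arithmetic and geometric means.
\end{proof}

For $N\leq4$, the stronger statement $u_4\leq0$ is known at all quadruples of sites, see~\cite{lebowitz,bricmont}.

\subsection{Correlations of arbitrary order}\label{subsec:gauss}

We use two classical facts about $n\times n$ matrices. By Sinkhorn's theorem~\cite{sinkhorn}, if all $M_{kl}$ are positive, then there are positive numbers $x_k,y_l$ such that $(x_kM_{kl}y_l)$ is doubly stochastic. By the Egorychev--Falikman theorem~\cite{egorychev,falikman}, the permanent of a doubly stochastic matrix is at least $n!/n^n$. Estimating a coefficient through such a scaling follows Gurvits's capacity method~\cite{gurvits}.

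\begin{theorem}[Gaussian inequality up to a constant]\label{thm:gauss}
For every $N\geq2$ and all sites $c_1,\ldots,c_{2n}$,
\[\av{s_{c_1}^1\cdots s_{c_{2n}}^1}\leq\Big(\frac{n^n}{n!}\Big)^2\sum_\pi\prod_{\{k,l\}\in\pi}g_{c_kc_l}\,,\]
where $\pi$ runs over the partitions of $\{1,\ldots,2n\}$ into pairs.
\end{theorem}

\begin{proof}
By continuity, we may assume all $J_{ab}$ to be positive. Then all $g_{ab}$ are positive, by the expansion in Lemma~\ref{lem:first}. Fix sites $a_1,\ldots,a_n,b_1,\ldots,b_n$ and set $M_{kl}:=\av{z_{a_k}\overline z_{b_l}}=2g_{a_kb_l}$. We claim that
\begin{equation}\label{eq:permanent}
\av{z_{a_1}\cdots z_{a_n}\overline z_{b_1}\cdots\overline z_{b_n}}\leq\Big(\frac{n^n}{n!}\Big)^2\per M\,.
\end{equation}
Choose $x_k,y_l$ by Sinkhorn's theorem and set $X:=\sum_kx_kz_{a_k}$, $Y:=\sum_ly_l\overline z_{b_l}$, so that $\av{XY}=n$. With $u_a^\pm$ as in the proof of Theorem~\ref{thm:null}, let $v:=\sum_kx_ku_{a_k}^++\sum_ly_lu_{b_l}^-\in\overline\Gamma$. Invariance under rotations of the plane spanned by $e_0,e_1$ gives
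\[\phi(\tau):=\frac{F(\tau v)}{F(0)}=\av{e^{\tau(X-Y)}}=\sum_{m\geq0}(-\tau^2)^m\frac{\av{X^mY^m}}{m!^2}\,.\]
We approximate $v$ by elements of $\Gamma$ and apply Proposition~\ref{prop:tube} and Hurwitz's theorem. Since $\phi(0)=1$, the function $\phi$ has no zeros in the upper half-plane. Being even, it has only real zeros.

As an entire function of $\tau^2$, $\phi$ has order at most $1/2$. By Hadamard's theorem, $\phi(\tau)=\prod_j(1-\lambda_j\tau^2)$ with $\lambda_j>0$ and $\sum_j\lambda_j=\av{XY}=n$. The $n$-th elementary symmetric function of the $\lambda_j$ is at most $n^n/n!$. Every term in the expansion of $\av{X^nY^n}$ is nonnegative by Lemma~\ref{lem:first}, so
\[\Big(\prod_kx_ky_k\Big)\,\av{z_{a_1}\cdots z_{a_n}\overline z_{b_1}\cdots\overline z_{b_n}}\leq\frac{\av{X^nY^n}}{n!^2}\leq\frac{n^n}{n!}\,.\]
The Egorychev--Falikman theorem gives $(\prod_kx_ky_k)\per M\geq n!/n^n$, and~\eqref{eq:permanent} follows.

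Now substitute $s^1=(z+\overline z)/2$. Only terms with $n$ factors of each kind contribute, so
\[\av{s_{c_1}^1\cdots s_{c_{2n}}^1}=4^{-n}\sum_{|I|=n}\Big\langle\prod_{k\in I}z_{c_k}\prod_{l\notin I}\overline z_{c_l}\Big\rangle\leq\Big(\frac{n^n}{n!}\Big)^22^{-n}\sum_{|I|=n}\per\,(g_{c_kc_l})_{k\in I,\,l\notin I}\,.\]
Each partition into pairs occurs exactly $2^n$ times in the last sum.
\end{proof}

The inequality holds with constant $1$ for $N=1$ by~\cite{newmangauss} and for $N\leq4$ by~\cite{bricmont}. For every $N$, the constant in~\eqref{eq:permanent} can be replaced by $1$ in the following case.

\begin{proposition}
For all sites $a_1,\ldots,a_n,b$,
\[\av{z_{a_1}\cdots z_{a_n}\,\overline z_b^{\,n}}\leq n!\prod_{k=1}^n\av{z_{a_k}\overline z_b}\,.\]
\end{proposition}

\begin{proof}
Let $h$ equal $2\varepsilon e_1$ at $b$ and $0$ elsewhere, with $\varepsilon>0$. Repeated use of~\eqref{eq:null} gives $\av{z_{a_1}\cdots z_{a_n}}_h\leq\prod_k\av{z_{a_k}}_h$. Up to $O(\varepsilon^{n+1})$, the two sides equal $\varepsilon^n\av{z_{a_1}\cdots z_{a_n}\overline z_b^{\,n}}/n!$ and $\varepsilon^n\prod_k\av{z_{a_k}\overline z_b}$.
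\end{proof}

\begin{remark}\label{rmk:limit}
Stability along the rays $u_a^\pm$ cannot by itself give the constant $1$ in~\eqref{eq:permanent}. Let $K$ be the $2\times2$ matrix with rows $(1,1)$ and $(1,-1)$. The polynomial
\[x_1x_2\det\big(\operatorname{diag}(x_1^{-1},x_2^{-1})-K\operatorname{diag}(y_1,y_2)K^{\mathsf T}\big)=1-(x_1+x_2)(y_1+y_2)+4x_1x_2y_1y_2\]
does not vanish when all four variables lie in the upper half-plane, because the matrix then has negative definite imaginary part. Its top coefficient is $4$, while the corresponding permanent is $2$.
\end{remark}

\appendix
\section*{Appendix}
\addcontentsline{toc}{section}{Appendix}
\setcounter{section}{1}
\setcounter{theorem}{0}

Here we prove Proposition~\ref{prop:tube}. Following the general scheme of Lieb and Sokal~\cite{liebsokal}, we introduce the couplings through differential operators acting on the field variables. For distinct sites $a,b$, set
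\[D_{ab}:=\Big(\frac\partial{\partial p_a^0}+\frac\partial{\partial p_b^0}\Big)^2-\sum_{j\geq1}\Big(\frac\partial{\partial p_a^j}+\frac\partial{\partial p_b^j}\Big)^2\,.\]
The main step is a Lorentzian analog of the classical fact that the backward heat flow keeps zeros out of a half-plane, see~\cite{debruijn}. We first determine how a simple zero on the edge of the tube moves.

\begin{lemma}\label{lem:edge}
Let $Q$ be a stable polynomial and $w\in\Gamma$. If $Q(0)=0$ and $\partial_wQ(0)=1$, then $\im(D_{ab}Q)(0)\leq0$.
\end{lemma}

\begin{proof}
The linear part $\ell(p)=\lim_{\varepsilon\to0^+}Q(\varepsilon p)/\varepsilon$ of $Q$ is nonzero, hence stable. Since $\ell(w)$ is real, $\ell^\natural$ vanishes at $iw\in T$. By Lemma~\ref{lem:standard}, $\ell^\natural\equiv0$. Thus $Q^\natural$ has no constant or linear terms, and the real quadratic form
\[R(p):=-\lim_{\varepsilon\to0^+}\varepsilon^{-2}Q^\natural(\varepsilon p)\]
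is stable or zero. We have to show that $D_{ab}R\geq0$, and we may assume $R\not\equiv0$.

The form $R$ has no zeros in $\Gamma$, because $R(iy)=-R(y)$. Moreover, $Q(\tau w)=\tau\prod_j(1-\tau/\tau_j)$ with $\im\tau_j\leq0$, so $R(w)=\sum_j\im\tau_j^{-1}\geq0$. Hence $R>0$ on the connected set $\Gamma$.

For $v\in\rr^N$, let $\iota(v)\in V$ equal $v$ at $a$ and $b$, and $0$ elsewhere. For $\varepsilon>0$, the linear map $\iota_\varepsilon(v):=\iota(v)+\varepsilon v^0w$ sends $\overline C\setminus\{0\}$ into $\Gamma$. The quadratic form $r:=R\circ\iota_\varepsilon$ is therefore positive on $\overline C\setminus\{0\}$, and it attains its minimum on the hyperboloid $\{v\in C:q(v)=1\}$.

The Lorentz transformations preserving $C$ act transitively on this hyperboloid and commute with the wave operator $\Box:=\partial_0^2-\sum_{j\geq1}\partial_j^2$. To compute $\Box r$, we may thus assume the minimum to be at $e_0$. Then, for $j\geq1$,
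\[r(e_j+\tau e_0)=r(e_j)+\tau^2r(e_0)\,.\]
This polynomial has no zeros in the upper half-plane, because $R$ is stable. It follows that $r(e_j)\leq0$, and so
\[\Box r=2r(e_0)-2\sum_{j\geq1}r(e_j)>0\,.\]
Letting $\varepsilon\to0$ gives $D_{ab}R=\Box(R\circ\iota)\geq0$.
\end{proof}

\begin{lemma}\label{lem:flow}
If $P$ is a stable polynomial and $t\geq0$, then $e^{-tD_{ab}}P$ is a stable polynomial.
\end{lemma}

\begin{proof}
Write $D:=D_{ab}$. For $t>0$ and $P_t(p):=P(\sqrt t\,p)$, we have
\begin{equation}\label{eq:scaling}
(e^{-tD}P)(\sqrt t\,p)=(e^{-D}P_t)(p)\,,
\end{equation}
so it suffices to treat $t=1$. Suppose the statement fails for a polynomial of degree $m$. After a real translation, its image under $e^{-D}$ vanishes at $iw$ for some $w\in\Gamma$.

Let $\mathcal K$ be the set of stable polynomials of degree at most $m$ whose coefficient vector has norm $1$. It is compact by Hurwitz's theorem. Set
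\[\kappa:=\sup\{\delta>0:(e^{-D}P)(i\delta w)=0\text{ for some }P\in\mathcal K\}\geq1\,.\]
This number is finite. Otherwise, by~\eqref{eq:scaling}, there would be $t_n\to0$ and $P_n\in\mathcal K$ with $(e^{-t_nD}P_n)(iw)=0$, and a limit point of $(P_n)$ would be a stable polynomial vanishing at $iw$. By compactness, the supremum is attained.

We claim that, for every stable $P$ of degree at most $m$ and every $t>0$,
\begin{equation}\label{eq:shifted}
e^{-tD}P\text{ has no zeros in }T+i\kappa\sqrt t\,w\,.
\end{equation}
Again it suffices to take $t=1$. Suppose $e^{-D}P$ vanishes at $x+iy+i\kappa w$, with $x\in V$ and $y\in\Gamma$. Choose $\eta>0$ with $y-\eta w\in\Gamma$. The translate of $P$ by $x+i(y-\eta w)$ is stable, and its image under $e^{-D}$ vanishes at $i(\kappa+\eta)w$. This contradicts the definition of $\kappa$.

Now choose $P$ attaining the supremum. The polynomial $\tau\mapsto(e^{-D}P)((i\kappa+\tau)w)$ is not identically zero by~\eqref{eq:shifted}, and it vanishes at $0$ to some order $k\geq1$. Then $\partial_w^{k-1}P$ is nonzero, hence stable by Lemma~\ref{lem:standard}. Replacing $P$ by a suitable multiple of $\partial_w^{k-1}P$, we may assume that
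\[Q(p):=(e^{-D}P)(p+i\kappa w)\]
satisfies $Q(0)=0$ and $\partial_wQ(0)=1$. By~\eqref{eq:shifted}, $Q$ is stable.

The implicit function theorem provides a differentiable function $\tau(t)$, defined near $t=1$, with
\[\tau(1)=0,\qquad(e^{-tD}P)\big((i\kappa+\tau(t))w\big)=0,\qquad\tau'(1)=(DQ)(0)\,.\]
Lemma~\ref{lem:edge} gives $\im\tau'(1)\leq0$. On the other hand,~\eqref{eq:shifted} gives $\kappa+\im\tau(t)\leq\kappa\sqrt t$ on both sides of $t=1$, with equality at $t=1$. Therefore $\im\tau'(1)=\kappa/2>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tube}]
Let $j_1<j_2<\ldots$ be the positive zeros of the Bessel function of the first kind of order $N/2-1$. Poisson's integral and the product formula for this function~\cite[\S3.3, \S15.25, \S15.41]{watson} give, for $h\in\cc^N$ and the uniform probability measure on the sphere,
\begin{equation}\label{eq:bessel}
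\int_{S^{N-1}}e^{h\cdot s}\,ds=\prod_{k\geq1}\Big(1+\frac{h\cdot h}{j_k^2}\Big)\,.
\end{equation}
Let $F_0$ denote the function $F$ for vanishing couplings. By~\eqref{eq:bessel}, it is the locally uniform limit of the polynomials
\[P_n(p):=\prod_{a\in\Lambda}\prod_{k=1}^n\Big(1-\frac{q(p_a)}{j_k^2}\Big)\,,\]
which are stable by Example~\ref{ex:quadric}. Set $L:=\frac12\sum_{\{a,b\}}J_{ab}D_{ab}$. The operators $D_{ab}$ commute, so $e^{-L}P_n$ is a stable polynomial by Lemma~\ref{lem:flow}.

To pass to the limit, write $\Vert p\Vert:=\sum_{a,j}|p_a^j|$. Formula~\eqref{eq:bessel} gives
\[|P_n(p)|\leq\prod_a\prod_{k\geq1}\Big(1+\frac{|p_a|^2}{j_k^2}\Big)\leq e^{\Vert p\Vert}\,.\]
For a multi-index $\alpha$, Cauchy's estimate on the polydisc whose radii are the entries of $\alpha$ yields $|\partial^\alpha P_n(p)|\leq e^{|\alpha|+\Vert p\Vert}$. Hence $|L^mP_n(p)|\leq c^me^{\Vert p\Vert}$, with $c$ independent of $m,n,p$. By dominated convergence,
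\[e^{-L}P_n\longrightarrow\sum_{m\geq0}\frac{(-L)^mF_0}{m!}\qquad\text{locally uniformly}\,.\]
The operator $D_{ab}$ multiplies the integrand of $F_0$ by $-|s_a+s_b|^2=-2-2s_a\cdot s_b$. The limit above is therefore $\exp\big(\sum_{\{a,b\}}J_{ab}\big)\,F$, and $F\in\LL$.
\end{proof}

\end{document}
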